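\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cc}[1]{\overline{#1}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\dfn}[1]{{\bf #1}}

\title[Paying for the gaps]{Paying for the gaps: A characterization of peak sets for analytic H\"older classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $0<\alpha<1$, and let $A^\alpha$ be the algebra of analytic functions on the disk which are H\"older continuous of order $\alpha$. The problem of describing the peak sets of $A^\alpha$ goes back to Novinger and Oberlin and to Dyn'kin in 1978. We show that a closed set is a peak set exactly when an explicit quantity attached to its finite subsets, which we call the toll, stays bounded. On the line, the same sets are exactly the singular spectra of rank one Friedrichs models with H\"older exponent $\alpha/2$. We also show that peak sets are preserved by Dini smooth changes of variable but not by $C^1$ ones, so that no bi-Lipschitz invariant condition can describe them.
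\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $0<\alpha<1$. Let $A^\alpha$ be the algebra of analytic functions on the unit disk $\D$ which are H\"older continuous of order $\alpha$ on $\cc\D$. A closed proper subset $E$ of the circle $\T$ is a \dfn{peak set} for $A^\alpha$ if there is a $g\in A^\alpha$ with
\[
g=1 \text{ on } E, \qquad |g|<1 \text{ on } \cc\D\setminus E.
\]
We will work on the upper half plane $\Pi$. After a rotation, $E$ is the image of a compact subset of $\R$ under $z\mapsto \frac{z-i}{z+i}$, and we call a compact subset of $\R$ a peak set when its image is one.

The problem of describing these sets was raised by Novinger and Oberlin \cite{no78} and by Dyn'kin \cite{dyn78}. The answers they conjectured were disproved by J\"oricke \cite{jor87} and by Noell and Wolff \cite{nw89}. Noell and Wolff also found the best Lorentz space conditions on the lengths of the complementary arcs, and showed that these lengths do not decide the matter. Further results are in \cite{bru83, bom87}. For a survey, which names the characterization as the major open problem of the subject, see \cite{noe19}.

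Let $E\subset\R$ be compact and nonempty. A \dfn{gap} of $E$ is a component of $\R\setminus E$. We write $d_E(x)=\dist(x,E)$, we write $|E|$ for Lebesgue measure, and we write $\widehat E=[\min E,\max E]$. The \dfn{Cauchy transform} of a finite measure $\sigma$ is
\[
F_\sigma(z)=\int\frac{\dd\sigma(t)}{t-z}.
\]
Two exponents are fixed throughout:
\[
\beta=\frac{1-\alpha}{1+\alpha},\qquad \gamma=\frac{1-\alpha}{\alpha}.
\]

Let $\sigma$ be a probability measure whose support is a finite set $X=\{x_0<\dots<x_N\}$. Then $F_\sigma$ has exactly one zero $c_j$ in each interval $(x_{j-1},x_j)$. Define the \dfn{toll of $\sigma$} to be
\begin{equation}\label{toll}
T(\sigma)=\sum_{j=1}^N\left[\nu_j^{\,\beta}+\left(\frac{\nu_j}{d_X(c_j)}\right)^{\gamma}\right],
\qquad
\nu_j=\frac1{F_\sigma'(c_j)}=\frac{\prod_{i}|c_j-x_i|}{\prod_{i\ne j}|c_j-c_i|}.
\end{equation}
The last equality holds because $F_\sigma(z)=-\prod(z-c_i)/\prod(z-x_i)$. By partial fractions, every choice of points $c_j\in(x_{j-1},x_j)$ comes from exactly one such $\sigma$. Define the \dfn{toll of $E$} to be
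\[
T(E)=\sup_{X}\ \inf_{\sigma}\ T(\sigma),
\]
where $X$ runs over the nonempty finite subsets of $E$ and $\sigma$ over the probability measures with support $X$. Thus $T(E)$ is finite when each finite subset of $E$ can be interlaced by points $c_j$ so that the sums \eqref{toll} are uniformly bounded.

Given $\ph\in L^2(\R)$, the \dfn{Friedrichs model} $H_\ph$ is the self-adjoint operator on $L^2(\R)$ given by
\[
(H_\ph u)(x)=xu(x)+\langle u,\ph\rangle\ph(x).
\]
Its \dfn{singular spectrum} is the spectrum of its restriction to the orthogonal complement of the absolutely continuous subspace.

\begin{theorem}\label{mainthm}
Let $0<\alpha<1$. Let $E\subset\R$ be compact and nonempty. The following are equivalent:
\begin{enumerate}
\item $E$ is a peak set for $A^\alpha$;
\item $T(E)<\infty$;
\item $|E|=0$, and there is a probability measure $\sigma$ on $E$ such that
\begin{equation}\label{deficit}
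\int_{\widehat E}\Big(d_K(x)^{-\alpha}-|F_\sigma(x)|\Big)_+\dd x<\infty,
\end{equation}
where $K=E\cup\{x\in\R\setminus E: F_\sigma(x)=0\}$;
\item $E$ is the singular spectrum of $H_\ph$ for some compactly supported $\ph$ which is H\"older continuous of order $\alpha/2$.
\end{enumerate}
\end{theorem}

Condition (2) involves only distances between finitely many points. Condition (3) is the easier one to verify in examples, as $\sigma$ is subject to no regularity assumption. Both are sensitive to the exact positions of the points of $E$. Our second result shows that every characterization must share this feature.

\begin{theorem}\label{changethm}
Let $0<\alpha<1$.
\begin{enumerate}
\item An increasing $C^1$ diffeomorphism of $\R$ whose derivative is locally Dini continuous maps peak sets for $A^\alpha$ to peak sets for $A^\alpha$.
\item For each $\ep>0$ there are a compact set $E$ and a $C^1$ diffeomorphism $h$ of $\R$ such that $h(E)$ is a peak set for $A^\alpha$ and $E$ is not. Moreover, $h$ is the identity off $[-1,1]$, $|h'-1|<\ep$ everywhere, and $h'=1$ on $E$.
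\end{enumerate}
\end{theorem}

In Part (2), the gaps of the two sets occur in the same order, and the ratio of the lengths of corresponding gaps tends to $1$.

We prove Theorem \ref{mainthm} in three steps. That (1) and (4) each imply (2) is Theorem \ref{necessity}. That (2) implies (3) is Lemma \ref{limitlemma}. That (3) implies (1) and (4) is given in Corollaries \ref{peakcor} and \ref{friedcor}. Theorem \ref{changethm} is proven in Section \ref{changes}.

\section{Motivation and application}

The strongest earlier results are those of Noell and Wolff, which we quote from \cite[Theorems 3.1--3.3]{noe19}. Here $L^{1,q}$ is the Lorentz space on $\widehat E$.

\begin{theorem}[Noell, Wolff \cite{nw89}]\label{nw}
Let $E$ be compact with $|E|=0$.
\begin{enumerate}
\item If $d_E^{-\alpha}\in L^1$, then $E$ is a peak set for $A^\alpha$.
\item If $E$ is a peak set for $A^\alpha$, then $d_E^{-\alpha}\in L^{1,1/\alpha}$.
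\item Let $E$ be a Cantor set whose $n$th stage consists of $2^n$ intervals of length $l_n$, where $l_{n+1}/l_n\to2^{-1/(1-\alpha)}$. Then $E$ is a peak set for $A^\alpha$ if and only if $\sum(2^nl_n^{1-\alpha})^{2/(1+\alpha)}<\infty$.
\end{enumerate}
Parts (1) and (2) are sharp in the scale of Lorentz spaces.
\end{theorem}

Bomash \cite{bom87} proved that $E\subset \T$ is a peak set if and only if there is a positive measure on $\T$ such that the reciprocal of the modulus of its Herglotz integral is a H\"older function of order $\alpha$ on $\T$ vanishing on $E$. This moves the smoothness requirement from a function to its modulus. Conditions (2) and (3) of Theorem \ref{mainthm} remove that requirement.

A \dfn{Pick function} is an analytic map from $\Pi$ to $\cc\Pi$. We will use both classical representations of such functions, for which see \cite{ad56}.

\begin{theorem}\label{reps}
Let $G$ be a nonconstant Pick function. Then
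\begin{align}
G(z)&=a_0+b_0z+\int\Big(\frac1{t-z}-\frac t{1+t^2}\Big)\dd\mu(t), \label{nevrep}\\
G(z)&=|G(i)|\exp\int\Big(\frac1{t-z}-\frac t{1+t^2}\Big)\xi(t)\dd t. \label{exprep}
\end{align}
Here $a_0\in\R$, $b_0\ge0$, the locally finite positive measure $\mu$ is the weak limit of $\frac1\pi\im G(x+iy)\dd x$ as $y\to0$, and $\xi(t)=\frac1\pi\arg G(t+i0)\in[0,1]$ almost everywhere. Conversely, the exponential in \eqref{exprep} is a Pick function for every measurable $\xi:\R\to[0,1]$.
\end{theorem}

We call $\mu$ the \dfn{Nevanlinna measure} of $G$. A peak function gives a H\"older Pick function $f$ which vanishes on $E$, so that $G=-1/f$ is infinite at both ends of each bounded gap. If $\mu$ had no mass in the gap, then $G$ would be real and increasing there. It would pass through zero, and $f$ would have a pole. So $\mu$ must spend some of its finite mass on every gap. The terms of \eqref{toll} estimate how much.

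Throughout, $u\lesssim v$ means that $u\le Cv$, where $C$ depends only on $\alpha$ unless we say otherwise.

\subsection{A metric test}

Discarding all cancellation in $F_\sigma$ gives a sufficient condition with positive terms. Let $3I$ be the interval with the same center as $I$ and three times the length.

\begin{corollary}\label{metric}
Let $|E|=0$. Suppose that there is a probability measure $\sigma$ on $E$ such that
\[
\sum_I\min\left\{|I|^{1-\alpha},\ \Big(\frac{|I|^2}{\sigma(3I)}\Big)^{\beta}\right\}<\infty,
\]
where $I$ runs over the bounded gaps of $E$. Then $E$ is a peak set for $A^\alpha$.
\end{corollary}
\begin{proof}
On $I$ we have $F_\sigma'\ge S$, where $S=\sigma(3I)/(2|I|)^2$. Hence $|F_\sigma|\ge Sd_K$ on $I$, and the integrand in \eqref{deficit} vanishes where $d_K>S^{-1/(1+\alpha)}$. Since $I$ contains at most one point of $K$, the integral over $I$ is $\lesssim\min\{|I|^{1-\alpha},S^{-\beta}\}$.
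\end{proof}

The first term of the minimum recovers Part (1) of Theorem \ref{nw}. The second, with $\sigma$ the Cantor measure, recovers the sufficiency in Part (3).

\subsection{Perturbation theory}\label{perturbation}

The Friedrichs model was one of the original reasons for studying peak sets \cite{fp84, noe19}. Pavlov and Petras \cite{pp70} showed that its singular spectrum is finite for H\"older exponents above $1/2$, and that this fails below $1/2$. Naboko \cite{nab87} bounded the size of the singular spectrum in the latter range, and Dyn'kin, Naboko and Yakovlev \cite{dny91} treated the borderline of finiteness. Theorem \ref{mainthm} determines which sets occur for compactly supported rank one perturbations, at every exponent below $1/2$.

We recall the standard facts that we need \cite[Chapters 11 and 12]{sim05}. Let $\ph\neq0$ be H\"older continuous with compact support. The \dfn{perturbation determinant}
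\[
D(z)=1+\int\frac{|\ph(t)|^2}{t-z}\dd t
\]
is a Pick function which is continuous on $\cc\Pi$. The subspace $L^2(\{\ph=0\})$ reduces $H_\ph$ and carries only absolutely continuous spectrum. On its orthogonal complement $\ph$ is cyclic, and the Aronszajn--Krein formula says that the spectral measure $\mu_\ph$ satisfies
\begin{equation}\label{ak}
F_{\mu_\ph}=1-1/D.
\end{equation}
So the singular spectrum is the closed support of the singular part of $\mu_\ph$, and $D$ vanishes on it.

\section{Elementary properties of Cauchy transforms and the toll}

We begin with the behavior of a Cauchy transform on an interval which carries no mass.

\begin{lemma}\label{elementary}
Let $U$ be the Cauchy transform of a nonzero finite positive measure which vanishes on an open interval $J$. For $x\in J$, let $d(x)$ be the distance from $x$ to $\partial J$, and let $d_*(x)$ be the distance from $x$ to $\partial J\cup\{c\in J:U(c)=0\}$. Then $U'>0$ on $J$, and for $x,x'\in J$,
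\begin{equation}\label{growth}
|U(x')-U(x)|\ge\tfrac12U'(x)\min\{d(x),|x'-x|\}.
\end{equation}
Moreover,
\begin{equation}\label{derivs}
U'(x)\,d_*(x)\le 2|U(x)|,\qquad |U''(x)|\,d(x)\le 2U'(x).
\end{equation}
\end{lemma}
\begin{proof}
Write $U=F_\sigma$. For $t\notin J$, the numbers $t-x$ and $t-x'$ have the same sign, and $|t-x'|\le|t-x|(1+|x'-x|/d(x))$. So
\[
|U(x')-U(x)|=|x'-x|\int\frac{\dd\sigma(t)}{(t-x)(t-x')}\ge U'(x)\frac{|x'-x|\,d(x)}{|x'-x|+d(x)},
\]
which gives \eqref{growth}. For the first part of \eqref{derivs}, move $x'$ in the direction in which $|U|$ decreases and let $|x'-x|\to d_*(x)$. The second part follows from $U''(x)=2\int(t-x)^{-3}\dd\sigma(t)$.
\end{proof}

\begin{lemma}\label{tolldeficit}
Let $\sigma$ be a probability measure with finite support $X$, and let $K$ be the union of $X$ and the zeros of $F_\sigma$. Then
\[
\int_{\widehat X}\big(d_K^{-\alpha}-|F_\sigma|\big)_+\dd x\lesssim T(\sigma).
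\]
\end{lemma}
\begin{proof}
On $(x_{j-1},x_j)$, inequality \eqref{growth} at the point $c_j$ gives
\[
|F_\sigma(x)|\ge\frac{\min\{d_X(c_j),d_K(x)\}}{2\nu_j}.
\]
So the integrand vanishes there unless $d_K(x)\le\rho$, where $\rho$ is the larger of $(2\nu_j)^{1/(1+\alpha)}$ and $(2\nu_j/d_X(c_j))^{1/\alpha}$. The integral over this gap is therefore at most $4\rho^{1-\alpha}/(1-\alpha)$, which is comparable to the $j$th term of \eqref{toll}.
\end{proof}

\begin{lemma}\label{limitlemma}
Let $\sigma_n$ be probability measures with finite supports $X_n$ which converge to a compact set $E$ in the Hausdorff metric. If $T(\sigma_n)$ is bounded, then $E$ satisfies condition (3) of Theorem \ref{mainthm}. In particular, (2) implies (3).
\end{lemma}
\begin{proof}
Let $K_n$ be the union of $X_n$ and the zeros of $F_{\sigma_n}$. By Lemma \ref{tolldeficit}, the functions $u_n=(d_{K_n}^{-\alpha}-|F_{\sigma_n}|)_+$ have integrals over $\widehat X_n$ bounded by some $C$. Fix $\la>0$. For large $n$ we have $d_{K_n}^{-\alpha}>2\la$ on $E$, so almost everywhere on $E$ either $u_n>\la$ or $|F_{\sigma_n}|>\la$. Boole's identity says that $|\{|F_{\sigma_n}|>\la\}|=2/\la$. Thus $|E\cap\widehat X_n|\le(C+2)/\la$. Letting $n\to\infty$ and then $\la\to\infty$ gives $|E|=0$.

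Pass to a subsequence along which $\sigma_n$ converges weakly to a probability measure $\sigma$ on $E$. Then $F_{\sigma_n}\to F_\sigma$ locally uniformly on $\C\setminus E$. Since $F_\sigma'>0$ on $\R\setminus E$, every point of $K$ is a limit of points of $K_n$, and so $\limsup d_{K_n}\le d_K$. Now \eqref{deficit} follows from Fatou's lemma.
\end{proof}

Peak functions and perturbation determinants can be treated together. Square roots of points of $\cc\Pi$ will always be taken in the closed first quadrant. For $u$ and $v$ in that quadrant,
\begin{equation}\label{quadrant}
|u+v|^2\ge|u|^2+|v|^2\ge|u-v|^2.
\end{equation}
We say a nonconstant Pick function $f$ is \dfn{admissible} if it is continuous on $\cc\Pi$ and
\begin{equation}\label{adm}
\big|\sqrt{f(z)}-\sqrt{f(x)}\big|\le|z-x|^{\alpha/2}\qquad(x\in\R,\ z\in\cc\Pi).
\end{equation}

\begin{lemma}\label{admissible}
If $E$ satisfies condition (1) or (4) of Theorem \ref{mainthm}, then some admissible function vanishes on $E$.
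\end{lemma}
\begin{proof}
It is enough to obtain \eqref{adm} up to a constant, since we may multiply $f$ by a positive number. If $g$ is a peak function, then $f(z)=i\big(1-g(\frac{z-i}{z+i})\big)$ is a Pick function which vanishes on $E$ and is H\"older continuous of order $\alpha$ on $\cc\Pi$. Apply \eqref{quadrant}.

In case (4), take $f=D$, put $w=|\ph|^2$, and let constants depend on $\ph$. We have $|w(t)-w(s)|\lesssim\sqrt{w(s)}\,|t-s|^{\alpha/2}+|t-s|^\alpha$, and hence
\[
|D'(s+iy)|=\left|\int\frac{w(t)-w(s)}{(t-s-iy)^2}\dd t\right|\lesssim\sqrt{w(s)}\,y^{\alpha/2-1}+y^{\alpha-1}.
\]
Let $r=|z-x|$, and integrate along the polygonal path through $x$, $x+ir$, $\re z+ir$ and $z$. On this path $\sqrt{w(s)}\lesssim\sqrt{w(x)}+r^{\alpha/2}$. Also $\pi w(x)=\im D(x)\le|D(x)|$. With $u=\sqrt{D(z)}$ and $v=\sqrt{D(x)}$, we get from \eqref{quadrant} that
\[
|u-v|\max\{|v|,|u-v|\}\le|u^2-v^2|\lesssim|v|r^{\alpha/2}+r^\alpha.
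\]
Therefore $|u-v|\lesssim r^{\alpha/2}$.
\end{proof}

\section{The toll lemma and the necessity of finite toll}

In this section $f$ is admissible, $G=-1/f$, and $\mu$ and $\xi$ represent $G$ as in Theorem \ref{reps}. We fix a bounded interval $I=(a,b)$ with $f(a)=f(b)=0$. The function $f$ may have further zeros in $I$. The first step bounds the height of $f$ over $I$ by the mass of $I$.

\begin{lemma}\label{height}
Let $M=\max_{[a,b]}|f|$. Then $M^\gamma\lesssim\mu(I)$.
\end{lemma}
\begin{proof}
As $f$ is nonconstant, $M>0$. Let $|f(x_*)|=M$ with $x_*\in I$, and let $x_-<x_*<x_+$ be the points nearest to $x_*$ at which $|f|=M/4$. By \eqref{adm}, there is an $\ep>0$ depending only on $\alpha$ such that, with $r=\ep M^{1/\alpha}$,
\[
|f(z)-f(x)|\le\frac M{1000}\qquad\text{for } x\in[x_-,x_+],\ z\in\cc\Pi,\ |z-x|\le r.
\]
For such $x$ and $z$ we have $|f(z)|\ge M/5$. Hence $\dist(x,\partial I)>r$ and
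\begin{equation}\label{nearconst}
|G(z)-G(x)|\le\frac1{50M}.
\end{equation}
We show that $\mu(I)\ge r/(4M)$, which is the claim. If $\im G(x)\ge1/(2M)$ for some $x\in[x_-,x_+]$, this follows by integrating $\frac1\pi\im G$ over $(x-r,x+r)$.

Suppose there is no such point. Since $|G|\ge1/M$, the function $\re G$ has constant sign on $[x_-,x_+]$. Moreover,
\begin{equation}\label{dip}
|\re G(x_\pm)|\ge\frac{7}{2M},\qquad|\re G(x_*)|\le\frac1M.
\end{equation}
Consider
\[
u(x)=\re\left(G(x+ir)-\int_I\frac{\dd\mu(t)}{t-x-ir}\right).
\]
This function is nondecreasing on $[x_-,x_+]$ by \eqref{nevrep}, because $\re(t-x-ir)^{-2}\ge0$ when $|t-x|\ge r$. By \eqref{nearconst}, it differs from $\re G$ by at most $\frac1{50M}+\frac{\mu(I)}r$. By \eqref{dip}, $\re G$ drops by at least $\frac5{2M}$ on one of $[x_-,x_*]$ and $[x_*,x_+]$. So $\frac1{50M}+\frac{\mu(I)}r\ge\frac5{4M}$, and $\mu(I)\ge r/M$.
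\end{proof}

We now remove the contribution of $I$ from the exponential representation. Define
\[
G_I(z)=\exp\int_I\frac{\xi(t)}{t-z}\dd t,\qquad Q(z)=\frac{G(z)}{(z-a)G_I(z)},\qquad c=a+\int_I\xi(t)\dd t.
\]
By \eqref{exprep}, $Q$ continues analytically across $I$, is positive on $I$, and satisfies
\begin{equation}\label{logQ}
\frac{Q'(z)}{Q(z)}=\int_{\R\setminus I}\frac{\xi(t)}{(t-z)^2}\dd t-\frac1{z-a}.
\end{equation}
Since $0\le\xi\le1$, it follows that on $I$
\begin{equation}\label{monotone}
(x-a)Q(x)\text{ is nondecreasing and }(b-x)Q(x)\text{ is nonincreasing}.
\end{equation}
If $\xi=0$ almost everywhere on $I$, then $G(x)=(x-a)Q(x)$ is bounded as $x\downarrow a$, contrary to $f(a)=0$. If $\xi=1$ almost everywhere on $I$, then $G(x)=(x-b)Q(x)$ is bounded as $x\uparrow b$, contrary to $f(b)=0$. Thus $a<c<b$.

The central estimate is the following, which we call the \emph{toll lemma}.

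\begin{lemma}[The toll lemma]\label{tolllemma}
Let $q=Q(c)$ and $d=\dist(c,\partial I)$. Then
\[
q^{-\beta}+(qd)^{-\gamma}\lesssim\mu(I).
\]
\end{lemma}
\begin{proof}
Define $\rho>0$ by $\rho^{1-\alpha}=\mu(I)$. We must show that
\begin{equation}\label{goal}
q\gtrsim\rho^{-1-\alpha},\qquad qd\gtrsim\rho^{-\alpha}.
\end{equation}
Lemma \ref{height} gives $|f(c)|\lesssim\rho^\alpha$. So, by \eqref{adm},
\begin{equation}\label{lower}
|G(c+iy)|\gtrsim(\rho+y)^{-\alpha}\qquad(y>0).
\end{equation}
We compare this with two upper bounds.

The Pick function $G_I$ is analytic off $[a,b]$, real on $\R\setminus[a,b]$, and equal to $1-(c-a)/z+O(z^{-2})$ at infinity. Thus $G_I=1+F_{\mu_I}$ for a positive measure $\mu_I$ of mass $c-a$ on $[a,b]$. There is no atom at $b$, because $G_I>0$ on $(b,\infty)$. On $I$, Stieltjes inversion gives $\dd\mu=(t-a)Q(t)\dd\mu_I$. Using $\frac{z-a}{t-z}=\frac{t-a}{t-z}-1$, we obtain
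\begin{equation}\label{localrep}
G(z)=Q(z)\left(z-c+\int_I\frac{\dd\mu(t)}{Q(t)(t-z)}\right).
\end{equation}
By \eqref{logQ}, $|Q'/Q|\le3/d$ on the vertical line through $c$. So $|Q(c+iy)|\le e^3q$ for $0<y\le d$. By \eqref{monotone}, $Q(t)\ge qd/(d+|t-c|)$ on $I$. Therefore \eqref{localrep} gives
\begin{equation}\label{upper1}
|G(c+iy)|\le e^3\Big(qy+\frac{2\mu(I)}y\Big)\qquad(0<y\le d).
\end{equation}
For the second bound, write
\[
\frac{G(z)}{Q(z)}=(z-a)\exp\int_I\frac{\xi(t)}{t-z}\dd t=(z-b)\exp\int_I\frac{\xi(t)-1}{t-z}\dd t.
\]
At $z=c+id$, use the first expression if $d=c-a$ and the second if $d=b-c$. The integral then has modulus at most $1$, so
\begin{equation}\label{upper2}
|G(c+id)|\le\sqrt2\,e^4qd.
\end{equation}

Let $A$ be large, depending only on $\alpha$. If $d\ge A\rho$, take $y=A\rho$ in \eqref{lower} and \eqref{upper1} to get
\[
(1+A)^{-\alpha}\rho^{-\alpha}\lesssim Aq\rho+A^{-1}\rho^{-\alpha},
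\]
with a constant independent of $A$. Since $\alpha<1$, the last term can be absorbed, and \eqref{goal} follows. If $d<A\rho$, then \eqref{lower} and \eqref{upper2} give $\rho^{-\alpha}\lesssim qd\lesssim q\rho$, which is again \eqref{goal}.
\end{proof}

To pass from $G$ to a rational function, we push the mass of $\xi$ to the left in every gap. This rearrangement was used for reflectionless functions by Poltoratski and Remling \cite{pr09}.

\begin{theorem}\label{necessity}
If an admissible function vanishes on the compact set $E$, then $T(E)<\infty$. Consequently, conditions (1) and (4) of Theorem \ref{mainthm} each imply (2).
\end{theorem}
\begin{proof}
Let $E\subset[-R,R]$ with $R\ge1$, and let $X=\{x_0<\dots<x_N\}\subset E$. For $I_j=(x_{j-1},x_j)$, let $c_j$ and $Q_j$ be the point and the function defined above. Let $\sigma$ be the probability measure with support $X$ whose Cauchy transform vanishes at the $c_j$. We estimate $Q_j(c_j)$ by \eqref{exprep}.

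The integral over $|t|>2R$, and the term $t/(1+t^2)$ on $[-2R,2R]$, are bounded in terms of $R$. The kernel $1/(t-c_j)$ is negative on $[-2R,x_0]$, and its integral over $[x_N,2R]$ is at most $\log\frac{3R}{x_N-c_j}$. For $i\ne j$ it is decreasing on $I_i$, so
\[
\int_{I_i}\frac{\xi(t)}{t-c_j}\dd t\le\int_{x_{i-1}}^{c_i}\frac{\dd t}{t-c_j}=\log\frac{|c_i-c_j|}{|x_{i-1}-c_j|}.
\]
Hence, with $C$ depending only on $R$ and $|G(i)|$,
\[
Q_j(c_j)\le\frac{C}{(c_j-x_{j-1})(x_N-c_j)}\prod_{i\ne j}\frac{|c_i-c_j|}{|x_{i-1}-c_j|}=\frac C{\nu_j}.
\]
The toll lemma now gives $T(\sigma)\le C'\sum_j\mu(I_j)\le C'\mu([-R,R])$, with $C'$ independent of $X$. The last assertion follows from Lemma \ref{admissible}.
\end{proof}

\section{Filling the zeros and the construction of peak functions}

In this section $E$, $\sigma$ and $K$ are as in condition (3) of Theorem \ref{mainthm}. We write $F=F_\sigma$ and $d=d_K$. The function $F$ has at most one zero in each bounded gap of $E$, and none in the unbounded gaps. So $K$ is compact, $|K|=0$, and the points of $K\setminus E$ are isolated in $K$.

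We will construct a Pick function $G$ with $|G'|\le C|G|^{1+1/\alpha}$ on $\R\setminus E$. The use of this inequality, and the idea of adding local corrections to a measure where it fails, are due to Noell and Wolff \cite{nw89}; see \cite[Proposition 3.4]{noe19}. Mass placed at one zero of a Cauchy transform moves all the other zeros, so we will locate our corrections by a fixed point argument.

\subsection{The filling lemma}

\begin{lemma}\label{radii}
There are numbers $\rho_J>0$, indexed by the bounded gaps $J$ of $K$, such that $\sum_J\rho_J^{1-\alpha}<\infty$ and
\begin{equation}\label{floor}
|F(x)|\ge\tfrac12\rho_J^{-\alpha}\qquad\text{whenever } x\in J \text{ and } d(x)>\rho_J.
\end{equation}
\end{lemma}
\begin{proof}
On $J=(a,b)$ the function $|F|$ is monotone. Suppose that it increases; the other case is symmetric. Let $\rho_J$ be the supremum of those $u\in(0,|J|/2]$ for which $|F(a+u)|\le u^{-\alpha}/2$. Such $u$ exist because $|F|$ is bounded near $a$. Monotonicity gives \eqref{floor}. It also shows that the integrand in \eqref{deficit} is at least $(x-a)^{-\alpha}/2$ on $(a,a+\rho_J)$. So its integral over $J$ is at least $\rho_J^{1-\alpha}/2$.
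\end{proof}

\begin{lemma}[The filling lemma]\label{filling}
There are a finite positive measure $\omega$ on $\widehat K$ and a function $s$ on $\R\setminus K$ with $0<s\le d$ such that, writing $W=F_\omega$ and taking boundary values from $\Pi$:
\begin{enumerate}
\item $\omega$ has an atom at every finite endpoint of every gap of $K$, and on each gap $J$ it has a density in $C_c^\infty(J)$;
\item on $\R\setminus K$, $W$ has no zeros and $|W^{(k)}|\lesssim|W|s^{-k}$ for $k=1,2$;
\item on $\R\setminus K$, $1+|F|+|W|\gtrsim s^{-\alpha}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\psi\in C_c^\infty(-1,1)$ with $0\le\psi\le1$ and $\psi=1$ on $[-\frac12,\frac12]$. Let $\Psi$ be the Cauchy transform of $\psi\dd t$. Choose $A\ge1$ so that $|\Psi^{(k)}(x)|\le A(1+|x|)^{-k}$ on $\R$ for $k=0,1,2$, and put $\ep=1/(8A)$. Let $\omega_0$ be the sum of unit atoms at $\min K$ and $\max K$ and, for each bounded gap $J$, atoms of mass $\rho_J^{1-\alpha}$ at both endpoints of $J$.

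Let $\mathcal X$ be the set of families $\eta=(\eta_J)$, where $\eta_J$ is a positive measure on $\cc J$ of mass at most $\rho_J^{1-\alpha}$. In the product of the weak-$*$ topologies, $\mathcal X$ is compact, convex and metrizable. Given $\eta$, let $U_J$ be the Cauchy transform of $\omega_0+\sum_{J'\ne J}\eta_{J'}$. On $J$ this function increases from $-\infty$ to $+\infty$. Let $c_J$ be its zero there, and set
\[
S_J=U_J'(c_J),\qquad r_J=\min\big\{\rho_J,\ S_J^{-1/(1+\alpha)}\big\}.
\]
We have $r_J\le d(c_J)$. This is clear if $d(c_J)\ge\rho_J$, and otherwise it follows from $S_J\ge\rho_J^{1-\alpha}d(c_J)^{-2}\ge d(c_J)^{-1-\alpha}$. So the measure
\[
\tilde\eta_J=\ep S_Jr_J\,\psi\Big(\frac{t-c_J}{r_J}\Big)\dd t
\]
has compact support in $J$. Its mass is at most $2\ep S_Jr_J^2\le r_J^{1-\alpha}\le\rho_J^{1-\alpha}$. Thus $\eta\mapsto\tilde\eta$ maps $\mathcal X$ into itself.

This map is continuous. Indeed, as $\sum\rho_J^{1-\alpha}<\infty$, convergence in $\mathcal X$ implies weak convergence of the measures defining $U_J$. Hence $U_J$ and $U_J'$ converge locally uniformly on $J$, and $c_J$, $S_J$ and $r_J$ converge. By the Schauder--Tychonoff theorem there is a fixed point $\eta$. Put $\omega=\omega_0+\sum\eta_J$, so that (1) holds.

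On the unbounded gaps take $s=d$. There $|W|\ge1/d$, which gives (3), and (2) follows from \eqref{derivs}.

Now fix a bounded gap $J$ and drop it from the notation. On $J$ we have
\[
W(x)=U(x)+\ep Sr\,\Psi\Big(\frac{x-c}r\Big),
\]
and we take
\[
s(x)=\min\big\{d(x),\ \max\{r,|x-c|\}\big\}.
\]
The second term of $W$ has modulus at most $Sr/8$. If $|x-c|\ge r/2$, then $|U(x)|\ge Sr/4$ by \eqref{growth}. If $|x-c|\le r/2$, then $\im W(x)=\pi\ep Sr$. In both cases,
\begin{equation}\label{Wsize}
|W|\gtrsim|U|+Sr.
\end{equation}
If $|x-c|\ge r/2$, then $U'(x)\le4|U(x)|/s(x)$ by \eqref{derivs}. If $|x-c|\le r/2\le d(c)/2$, then $U'(x)\le4S\le4Sr/s(x)$. So \eqref{Wsize} and \eqref{derivs} give
\begin{equation}\label{Uprime}
U'\lesssim|W|/s,\qquad|U''|\lesssim|W|/s^2.
\end{equation}
The $k$th derivative of the second term of $W$ is at most $Sr(r+|x-c|)^{-k}\lesssim|W|s^{-k}$ in modulus. This proves (2).

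To prove (3), we split into cases. If $d(x)>\rho$ and $s(x)\ge\rho$, apply \eqref{floor}. If $s(x)=d(x)\le\rho$, then $U'(x)\ge\rho^{1-\alpha}d(x)^{-2}\ge s(x)^{-1-\alpha}$, and \eqref{Uprime} gives $|W(x)|\gtrsim s(x)^{-\alpha}$. In the remaining case $s(x)<d(x)$ and $s(x)<\rho$. Then $r\le s(x)<\rho$, so $r=S^{-1/(1+\alpha)}$, and \eqref{Wsize} gives $|W(x)|\gtrsim Sr=r^{-\alpha}\ge s(x)^{-\alpha}$.
\end{proof}

\subsection{Peak functions}

The sum $F+W$ could be small where both terms are large. We avoid this cancellation by adding square roots.

\begin{theorem}\label{construction}
There is a Pick function $G$, smooth on $\cc\Pi\setminus E$ and analytic at infinity, such that:
\begin{enumerate}
\item $\im G\ge1$;
\item $|G^{(k)}|\le C|G|^{1+k/\alpha}$ on $\R\setminus E$ for $k=1,2$ and some $C$;
\item if $e$ is a finite endpoint of a gap of $E$, then $|G(x)|\to\infty$ as $x\to e$ within that gap, and $\inf_{y>0}y\im G(e+iy)>0$.
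\end{enumerate}
\end{theorem}
\begin{proof}
Let
\[
G_1=\big(\sqrt F+\sqrt W\big)^2+i=F+W+2\sqrt F\sqrt W+i.
\]
Each of the four summands is a Pick function. By \eqref{quadrant} and Lemma \ref{filling},
\[
|G_1|\ge\max\{1,|F|+|W|\}\gtrsim s^{-\alpha}\ge d^{-\alpha}\qquad\text{on }\R\setminus K.
\]
By \eqref{derivs}, $|F^{(k)}|\lesssim|F|s^{-k}$ there. So $|(\sqrt F)^{(k)}|\lesssim|F|^{1/2}s^{-k}$, and the same holds for $W$. Therefore
\[
|G_1^{(k)}|\lesssim|G_1|s^{-k}\lesssim|G_1|^{1+k/\alpha}\qquad(k=1,2).
\]

It remains to remove the singularities at the points $c_1,c_2,\dots$ of $K\setminus E$. Let $m_n=\omega(\{c_n\})$. At $c_n$ the function $F$ has a simple zero and $W$ has a simple pole. So $FW$ is analytic and nonzero there, and $G_1-m_n/(c_n-z)$ continues analytically to a neighborhood of $c_n$. We move these poles into the lower half plane one at a time, setting
\[
G_{n+1}=G_n+h_n,\qquad h_n(z)=\frac{m_n}{c_n-i\ep_n-z}-\frac{m_n}{c_n-z},\qquad \ep_n>0.
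\]
Each step replaces one term of $W$ by another Pick function. Hence
\begin{equation}\label{imag}
\im G_n\ge1,\qquad \im G_n(e+iy)\ge\omega(\{e\})/y\quad(e\in E).
\end{equation}

Let $C_n$ be the supremum of $|G_n^{(k)}|/|G_n|^{1+k/\alpha}$ over $k=1,2$ and the points of $\R\setminus E$ which are not poles of $G_n$. We can arrange that $C_{n+1}\le C_n+2^{-n}$. Indeed, if $u$ is small, $\ep_n\le u$ and $|x-c_n|\le u$, then the term $m_n/(c_n-i\ep_n-x)$ dominates $G_{n+1}$ and its first two derivatives. The quotients there are $O(u^{k\gamma})$, uniformly in $\ep_n$. Fix $u$ so that they are below $2^{-n}$. On $|x-c_n|\ge u$, the function $h_n$ and its first two derivatives tend to $0$ uniformly as $\ep_n\to0$, while $|G_n|\ge1$. So any small enough $\ep_n$ will do.

We also take $\ep_n$ so small that $|h_n|\le2^{-n}$ outside the disk of radius $d_E(c_n)/2$ about $c_n$. These disks accumulate only on $E$. So $G=G_1+\sum h_n$ is smooth on $\cc\Pi\setminus E$ and analytic at infinity, as $G_1$ is analytic at infinity. Properties (1) and (2), and the second half of (3), pass to the limit from \eqref{imag} and the bound on $C_n$. Each gap of $E$ meets at most one of the disks, and that disk stays away from the endpoints of the gap. So $|G-G_1|\le1$ in the gap near its endpoints, which gives the first half of (3).
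\end{proof}

For the rest of the section, constants may depend on $G$. Let $f=-1/G$ on $\cc\Pi\setminus E$ and $f=0$ on $E$. On $\R$ put $p=|f|^{1/\alpha}$, so that $p\le1$. Part (2) of Theorem \ref{construction} gives
\begin{equation}\label{fder}
|f^{(k)}|\lesssim p^{\alpha-k}\quad\text{on }\R\setminus E,\qquad k=0,1,2.
\end{equation}
Thus $p'$ is bounded on $\R\setminus E$. Since $p$ tends to $0$ at the endpoints of each gap and vanishes on $E$, it is Lipschitz on $\R$. Fix $\kappa>0$ such that $\frac12p(x)\le p(x')\le2p(x)$ whenever $|x'-x|\le\kappa p(x)$.

\begin{lemma}\label{holder}
Let $0<\theta<1$. Suppose that $|u|\lesssim p^\theta$ on $\R$, and that $u$ is locally Lipschitz on $\R\setminus E$ with $|u'|\lesssim p^{\theta-1}$. Then $u$ is H\"older continuous of order $\theta$ on $\R$.
\end{lemma}
\begin{proof}
If $0<|x'-x|\le\kappa p(x)$, then $|u(x')-u(x)|\lesssim p(x)^{\theta-1}|x'-x|\lesssim|x'-x|^\theta$. If $|x'-x|>\kappa p(x)$, then $p(x)$ and $p(x')$ are both $\lesssim|x'-x|$, and the bound on $|u|$ suffices.
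\end{proof}

\begin{corollary}\label{peakcor}
$E$ is a peak set for $A^\alpha$.
\end{corollary}
\begin{proof}
By \eqref{fder} and Lemma \ref{holder}, $f$ is H\"older continuous of order $\alpha$ on $\R$. It is also analytic at infinity. As $f$ is bounded and $|E|=0$, it is the Poisson integral of $f|_\R$. By the theorem of Hardy and Littlewood \cite[Theorem 5.1]{dur70}, its transplant to $\D$ belongs to $A^\alpha$. Moreover, $\im f>0$ off $E$, including at infinity. So $(i-f)/(i+f)$ gives a peak function.
\end{proof}

\subsection{Realization as a singular spectrum}

\begin{corollary}\label{friedcor}
$E$ is the singular spectrum of $H_\ph$ for some compactly supported $\ph$ which is H\"older continuous of order $\alpha/2$.
\end{corollary}
\begin{proof}
Let $\vartheta=\frac1\pi\arg f$, which is smooth on $\R\setminus E$. Choose $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1$ and $\chi=1$ near $\widehat E$, and define the Pick function
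\[
D(z)=\exp\int\frac{\chi(t)\vartheta(t)}{t-z}\dd t.
\]
Since $(1-\chi)\vartheta$ is smooth, the representation \eqref{exprep} for $f$ shows that $D/f$ is smooth and has no zeros on $\cc\Pi$. So $D$ is continuous on $\cc\Pi$, vanishes exactly on $E$, and tends to $1$ at infinity. Hence $D=1+F_{w\dd t}$, where $w=\frac1\pi\im D\ge0$ has compact support. By \eqref{fder}, $w\lesssim p^\alpha$ and $|w''|\lesssim p^{\alpha-2}$ off $E$.

We estimate $\ph=\sqrt w$ by the usual proof of Glaeser's inequality. For $x\notin E$ and $|r|\le\kappa p(x)$, Taylor's formula gives
\[
0\le w(x+r)\le w(x)+rw'(x)+Cr^2p(x)^{\alpha-2}.
\]
Where $w(x)>0$, take $r=\pm\kappa'\sqrt{w(x)}\,p(x)^{1-\alpha/2}$. This is allowed for a small constant $\kappa'$, because $w\lesssim p^\alpha$. We get $|\ph'|\lesssim p^{\alpha/2-1}$ wherever $\ph>0$. As $\ph$ is continuous, it is locally Lipschitz off $E$ with the same bound. By Lemma \ref{holder}, $\ph$ is H\"older continuous of order $\alpha/2$.

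The perturbation determinant of $H_\ph$ is $D$, so the singular spectrum is contained in $E$ by Section \ref{perturbation}. If $e$ is a finite endpoint of a gap of $E$, then Part (3) of Theorem \ref{construction} gives $D(e+iy)=O(y)$ as $y\to0$. By \eqref{ak}, $\mu_\ph$ has an atom at $e$. These points are dense in $E$, because $E$ has no interior.
\end{proof}

This completes the proof of Theorem \ref{mainthm}.

\section{Changes of variable}\label{changes}

\subsection{Dini smooth maps}

We prove Part (1) of Theorem \ref{changethm}. Let $X\subset E$ be finite and let $c_1,\dots,c_N$ interlace $X$. Apply $h$ to all of these points. The distances $d_X(c_j)$ change by bounded factors. Fix $j$ and put $\Delta(t)=\frac{h(t)-h(c_j)}{t-c_j}$. By \eqref{toll}, $\nu_j$ is multiplied by
\[
\Delta(x_{j-1})\Delta(x_N)\prod_{i\ne j}\frac{\Delta(x_{i-1})}{\Delta(c_i)}.
\]
On $\widehat E$ the function $\Delta$ lies between two positive constants. The intervals $[x_{i-1},c_i]$ are disjoint, so the logarithm of the product over $i$ is at most the total variation of $\log\Delta$ on $\widehat E$. If $\Omega$ is the modulus of continuity of $h'$ on $\widehat E$, then
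\[
|\Delta'(t)|=\frac{|h'(t)-\Delta(t)|}{|t-c_j|}\le\frac{\Omega(|t-c_j|)}{|t-c_j|}.
\]
So the Dini condition bounds this variation independently of $c_j$. Hence $T(h(E))\le C\,T(E)$, and Theorem \ref{mainthm} applies.

\subsection{Two sets which differ by a $C^1$ map}

We turn to Part (2). The Cauchy transform of two equal atoms vanishes at their midpoint. We will place a fine comb of points either at such a midpoint or slightly to one side, and repeat this at infinitely many scales. The combs at the midpoints turn out to have infinite total cost, and the displaced combs finite total cost.

Let $\ell_n=(n+n_0)^{-1/2}$ for $n\ge0$, where $n_0\ge100$ is large. Then
\begin{equation}\label{ells}
\sum\ell_n^2=\infty,\qquad\sum\ell_n^{2+\beta/2}<\infty.
\end{equation}
For $\theta\in\{0,1\}$ we construct finitely supported probability measures $\sigma_n^\theta$, starting with a unit atom at $0$. The atoms of $\sigma_n^\theta$ are indexed by a set $V_n$. The atom $v$ has position $x_v^\theta$ and mass $m_v$, and neither $V_n$ nor $m_v$ depends on $\theta$.

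Given $\sigma_n^\theta$, choose a small $L=L_n>0$, the same for both $\theta$. Write $\ell=\ell_n$, and put
\[
\la_v=\frac{\ell m_v}L,\qquad N_v=\big\lceil\ell L\la_v^{1/\alpha}\big\rceil,\qquad g_v=\frac{\ell L}{N_v}.
\]
To obtain $\sigma_{n+1}^\theta$, replace each atom $v$ by the following children:
\begin{itemize}
\item two \dfn{outer atoms} of mass $(1-\ell^2)m_v/2$ at $x_v^\theta\pm L$;
\item a \dfn{comb} of $N_v$ atoms, each of mass $\ell^2m_v/N_v=\la_vg_v$, at the points $x_v^\theta+\theta\sqrt\ell L+jg_v$ for $1\le j\le N_v$.
\end{itemize}
The Cauchy transform of the two outer atoms at $x_v^\theta+u$ is
\begin{equation}\label{outer}
(1-\ell^2)\frac{m_vu}{L^2-u^2}.
\end{equation}

As $L\to0$, we have $\la_v\to\infty$, $N_v\to\infty$ and $\la_vg_v^\alpha\to1$. So for all small $L_n$ the following hold for both $\theta$ and all $v\in V_n$:
\begin{enumerate}[(a)]
\item $\la_v\ge1$, $N_v\ge2$, and $\frac12\le\la_vg_v^\alpha\le1$;
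\item distinct atoms of $\sigma_n^\theta$ are more than $8L_n$ apart, $L_n\cdot\#V_n\le2^{-n}$, and $2L_n\le(\ell_{n-1}L_{n-1})^2$ if $n\ge1$;
\item on the disk $|z-x_v^\theta|\le L_n$, the Cauchy transform of those atoms of $\sigma_{n+1}^\theta$ which are not children of $v$ has modulus at most $\la_v$.
\end{enumerate}
The next lemma imposes one more smallness condition on $L_n$.

\begin{lemma}\label{cheap}
If $n_0$ is large and each $L_n$ is small enough, then $T(\sigma_n^1)$ is bounded.
\end{lemma}
\begin{proof}
Let $F$ be the Cauchy transform of $\sigma_{n+1}^1$. For a zero $c$ of $F$, let $d$ be its distance to the support. There are three kinds of gaps.

First, there are the gaps between children of different atoms. As $L\to0$, their total contribution to the toll tends to $T(\sigma_n^1)$.

Second, there are the $2\cdot\#V_n$ gaps between a comb and an outer atom. Here $d\le L$. The atoms within distance $d$ of the atom nearest to $c$ have total mass at least $\min\{\ell^2m_v,\la_vd\}\ge\ell^2m_vd/L$, and they lie within $2d$ of $c$. So $F'(c)d\ge\ell^2m_v/(4L)$ and $F'(c)\ge\ell^2m_v/(4L^2)$. The contribution of these gaps tends to $0$ with $L$.

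Third, there are the gaps inside a comb. Drop $v$ from the notation, and let $c$ be the zero between the $j$th and $(j+1)$st atoms of the comb. Then $F'(c)\ge\la g/d^2$ and $d\le g$. By (a), this gap contributes
\begin{equation}\label{combgap}
\lesssim g^{1-\alpha}\big((d/g)^{2\beta}+(d/g)^\gamma\big)\lesssim\la g\,(d/g)^\beta.
\end{equation}
Suppose that $N-j\ge\ell N$. By \eqref{outer}, the outer atoms contribute at least $\la/(2\sqrt\ell)$ to $F(c)$. The atoms of the comb, other than the two adjacent to $c$, contribute at least
\[
\la\Big(\sum_{k=2}^{N-j}\frac1k-\sum_{k=1}^{j-1}\frac1k\Big)\ge-\la\Big(2+\log\frac1\ell\Big).
\]
The atoms in (c) contribute at least $-\la$. For large $n_0$, these three contributions add up to at least $\la/(4\sqrt\ell)$. The adjacent atom on the right contributes a positive amount. Since $F(c)=0$, the adjacent atom on the left, which has mass $\la g$, must lie within $4\sqrt\ell g$ of $c$. Thus $d/g\le4\sqrt\ell$. Fewer than $\ell N$ values of $j$ remain. By \eqref{combgap}, the whole comb contributes
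\[
\lesssim N\la g\,(\ell^{\beta/2}+\ell)\lesssim\ell^{2+\beta/2}m_v.
\]

So $T(\sigma_{n+1}^1)\le T(\sigma_n^1)+2^{-n}+C\ell_n^{2+\beta/2}$ for small $L_n$, where $C$ depends only on $\alpha$. Now apply \eqref{ells}.
\end{proof}

Fix such a sequence $L_n$. By (b), all descendants of $v\in V_n$ lie within $2L_n$ of $x_v^\theta$, and these neighborhoods are disjoint. The supports of $\sigma_n^\theta$ converge in the Hausdorff metric to a compact set $E^\theta$ of measure zero, whose points correspond to the infinite lines of descent. By Lemma \ref{cheap}, Lemma \ref{limitlemma} and Theorem \ref{mainthm}, $E^1$ is a peak set for $A^\alpha$.

From now on write $x_v=x_v^0$. Let $B_v$ be the set of points of $E^0$ which descend from the comb of $v$.

\begin{lemma}\label{diffeo}
Given $\ep>0$, if $n_0$ is large, then there is a $C^1$ diffeomorphism $h$ with $h(E^0)=E^1$. It is the identity off $[-1,1]$, it satisfies $|h'-1|<\ep$, and $h'=1$ on $E^0$.
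\end{lemma}
\begin{proof}
Fix $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $\zeta=1$ on $[-\frac14,\frac14]$. Define
\[
h(x)=x+\sum_{n}\sum_{v\in V_n}\sqrt{\ell_n}\,L_n\,\zeta\Big(\frac{x-x_v}{L_n}\Big).
\]
The derivative of the term indexed by $v\in V_n$ is supported in the set
\[
P_v=\{x:L_n/4\le|x-x_v|\le L_n/2\}.
\]
By (b), the sets $P_v$ of one generation are disjoint. The set $E^0$, and all $P_u$ of later generations, lie within $2L_{n+1}\le\ell_nL_n$ of the support of $\sigma_{n+1}^0$. So their points are at distance at most $L_n/5$ or at least $9L_n/10$ from $x_v$. Thus the sets $P_v$ are pairwise disjoint and miss $E^0$.

Since $\ell_n\to0$, the differentiated series converges uniformly. So $h$ is $C^1$, $|h'-1|\le\sqrt{\ell_0}\,\|\zeta'\|_\infty$, and $h'=1$ on $E^0$. On $E^0$, the function $\zeta((x-x_v)/L_n)$ is the indicator of $B_v$. So $h$ adds $\sqrt{\ell_n}L_n$ for each $n$ at which the line of descent enters a comb. That is, $h(E^0)=E^1$.
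\end{proof}

\subsection{The undisplaced set is not a peak set}

We must rule out all peak functions for $E^0$, including those unrelated to the measures $\sigma_n^0$. The following theorem compares them with the limit of these measures.

\begin{theorem}[Poltoratski \cite{pol93}; see also \cite{jl04}]\label{polt}
Let $\tau$ be a finite positive measure on $\R$ and let $u\in L^1(\tau)$. Then
\[
\lim_{y\downarrow0}\frac{F_{u\tau}(x+iy)}{F_\tau(x+iy)}=u(x)
\]
for almost every $x$ with respect to the singular part of $\tau$.
\end{theorem}

\begin{lemma}\label{expensive}
$E^0$ is not a peak set for $A^\alpha$.
\end{lemma}
\begin{proof}
Suppose it is. Let $f$ be an admissible function vanishing on $E^0$, let $G=-1/f$, and let $\mu$ be the Nevanlinna measure of $G$. Let $\sigma$ be the weak limit of $\sigma_n^0$, which is singular since $|E^0|=0$.

Let $\mu_0$ be the restriction of $\mu$ to a bounded open interval containing $E^0$, so that $G-F_{\mu_0}$ is analytic near $E^0$. Apply Theorem \ref{polt} with $\tau=\sigma+\mu_0$ and $u\tau=\sigma$. Since $u>0$ $\sigma$-almost everywhere, $F_{\mu_0}/F_\sigma$ has a finite vertical limit $\sigma$-almost everywhere. As $\sigma$ is singular, also $|F_\sigma(x+iy)|\to\infty$ for $\sigma$-almost every $x$. So there are a Borel set $Y\subset E^0$ with $\sigma(Y)>0$ and a constant $C_0$ such that
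\begin{equation}\label{compare}
|G(x+iy)|\le C_0|F_\sigma(x+iy)|\qquad(x\in Y,\ 0<y\le1).
\end{equation}
Constants below may depend on $C_0$.

Call $v$ \emph{good} if $B_v$ meets $Y$. Under $\sigma$, the events $\bigcup_{v\in V_n}B_v$ are independent and have probabilities $\ell_n^2$. By \eqref{ells} and the Borel--Cantelli lemma, almost every point belongs to infinitely many $B_v$. Therefore
\begin{equation}\label{diverge}
\sum_{v\text{ good}}\sigma(B_v)\ge\int_Y\sum_v1_{B_v}\dd\sigma=\infty.
\end{equation}

Let $v\in V_n$ be good, let $x\in B_v\cap Y$, and let $z=x+i\ell L$, where $\ell=\ell_n$ and $L=L_n$. Then $|z-x_v|\le3\ell L$. In the Cauchy transform of $\sigma_{n+1}^0$ at $z$, the outer atoms of $v$ contribute at most $4\la_v$ in modulus, by \eqref{outer}. The comb contributes at most $\ell^2m_v/(\ell L)=\la_v$, and the other atoms at most $\la_v$, by (c). Passing from $\sigma_{n+1}^0$ to $\sigma$ moves mass by at most $2L_{n+1}$, and so changes the value at $z$ by at most $2L_{n+1}/(\ell L)^2\le1\le\la_v$. By \eqref{compare}, $|G(z)|\le7C_0\la_v$.

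The positive harmonic function $\re(e^{-i\pi/4}\sqrt G)$ lies between $|G|^{1/2}/\sqrt2$ and $|G|^{1/2}$, and it dominates the Poisson integral of its boundary values. Evaluating at $z$ gives
\[
\int_{x_v}^{x_v+\ell L}|G(t)|^{1/2}\dd t\lesssim\ell L\la_v^{1/2}=N_vg_v\la_v^{1/2}.
\]
For each pair of consecutive atoms of the comb, $E^0$ has a gap $I$ whose endpoints descend from these two atoms. By (b), $I$ meets the interval of integration in a set of length at least $g_v/2$. Put $M_I=\max_{\cc I}|f|$. Then $\sum M_I^{-1/2}\lesssim N_v\la_v^{1/2}$, where the sum is over these $N_v-1$ gaps. So at least half of them have $M_I\gtrsim1/\la_v\ge g_v^\alpha$. By Lemma \ref{height} and (a),
\[
\sum\mu(I)\gtrsim N_vg_v^{1-\alpha}\ge N_v\la_vg_v=\sigma(B_v).
\]
Different $v$ give different gaps. So \eqref{diverge} forces $\mu$ to have infinite mass on a bounded interval, which is impossible.
\end{proof}

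Lemmas \ref{diffeo} and \ref{expensive} complete the proof of Theorem \ref{changethm}.

\section{Commentary}

We close with two questions which our results leave open.

\subsection{Perturbations of higher rank}
Faddeev and Pavlov \cite{fp84} and Naboko \cite{nab87} consider operator valued Pick functions, which correspond to Friedrichs models with perturbations of higher rank. Theorem \ref{mainthm} covers only rank one, and the proof of the toll lemma depends on the scalar factorization $G=(z-a)QG_I$. We do not know whether trace class perturbations of the same smoothness produce any new singular spectra.

\subsection{Between $C^1$ and Dini}
Theorem \ref{changethm} does not identify the exact modulus of continuity of $h'$ which guarantees that $h$ preserves peak sets. Our example relies on the divergence of the sum of squares $\sum\ell_n^2$. It would be interesting to know whether a square Dini condition is the threshold.

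\end{document}
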